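# Random Polynomials without Real Zeros: Exact Asymptotics and Scale Decoupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial of large even degree $n$ with independent, identically distributed, centered coefficients is known to have no real zero with probability $n^{-3/4+o(1)}$. We prove that this probability equals $Cn^{-3/4}(1+O(n^{-\delta}))$, with $C>0$, whenever the coefficients have moments of all orders. This includes Gaussian coefficients and random signs. The same method shows that fractional Brownian motion stays below one up to time $T$ with probability $C_HT^{H-1}(1+O(T^{-\delta}))$, for every $H\in(0,1)$. It also gives pure exponential asymptotics for the persistence of a class of stationary Gaussian processes. The common ingredient is a Combes–Thomas estimate for the Helffer–Sjöstrand operator, which decouples distant scales uniformly in the barrier on which the process is conditioned.

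## 1. Introduction and main results

A random polynomial of even degree $n$ has about $(2/\pi)\log n$ real zeros on average, but it may have none. Littlewood and Offord [12] showed in 1939 that this event has probability $O(1/\log n)$ for the classical coefficient laws. Dembo, Poonen, Shao and Zeitouni [7] proved that the probability is $n^{-b+o(1)}$, and it is now known that $b=3/4$ [9, 15].

The error in the exponent leaves room for logarithmic or oscillating factors. We ask whether the probability is asymptotic to a constant multiple of $n^{-3/4}$.

The exponent is produced by the scales between $1/n$ and $1$ near $x=\pm1$. A constant would have to come from the two ends of this range. At one end the polynomial feels the law of its first and last coefficients, and at the other it feels its finite degree. One must show that the two ends become independent after conditioning on positivity in between. The limiting process is analytic, so it has neither a Markov property nor strong mixing.

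Ai, Fang and Hou [1] recently solved a two-ended problem of this kind for the complex zeros of the Gaussian power series. They localized a resolvent on dyadic scales and obtained a logarithmic term, a finite part and a power remainder. We carry this idea over to persistence probabilities, where no Fredholm determinant is available. It gives the exact asymptotics for random polynomials, and also for the one-sided exit problem of fractional Brownian motion.

### 1.1. The model and the stationary comparison

Let $a_0,a_1,\ldots$ be independent, identically distributed real random variables with mean zero, variance one and finite moments of all orders. Put
$$f_n(x)=\sum_{k=0}^n a_kx^k,\qquad n\ \text{even}.$$
Near $x=1$, write $x=e^{-u}$ and $u=e^{-t}$. The normalized polynomial is approximated by
$$X(t)=\sqrt{2u}\int_0^\infty e^{-uv}\,dW(v),\tag{1.1}$$
where $W$ is a Brownian motion. The covariance is $2\sqrt{uu'}/(u+u')=\operatorname{sech}((t-t')/2)$. We call $X$ the sech process.

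We use two known facts. FitzGerald, Tribe and Zaboronski [9] proved that
$$\lim_{T\to\infty}\frac1T\log\mathbb P\{X\ge0\text{ on }[0,T]\}=-\frac3{16}.\tag{1.2}$$
Theorem 1.1 of [7] states that the exponent of $\mathbb P\{f_n>0\text{ on }\mathbb R\}$ is four times this limit, so
$$\mathbb P\{f_n>0\text{ on }\mathbb R\}=n^{-3/4+o(1)}.\tag{1.3}$$

### 1.2. Exact asymptotics and conditioned coefficients

The following theorem is our main result.

**Theorem 1.1 (Probability of no real zero).** *There is a constant $C_*\in(0,\infty)$, depending on the law of $a_0$, such that, as $n\to\infty$ through even integers,*
$$\mathbb P\{f_n\text{ has no real zero}\}=C_*\,n^{-3/4}\bigl(1+O(n^{-1/1000})\bigr).$$

No density or symmetry is assumed. The constant is obtained as a limit, and we do not evaluate it in closed form. The exponent $1/1000$ has not been optimized.

The proof also describes the first coefficients under the conditioning.

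**Corollary 1.2.** *For each fixed $k_0$, the conditional law of $(a_0,\ldots,a_{k_0})$, given that $f_n$ has no real zero, converges in total variation at rate $O(n^{-1/1000})$.*

### 1.3. Stationary processes and fractional Brownian motion

Let $X$ be a centered stationary Gaussian process with continuous paths, variance one and covariance $r(t)=\int e^{i\omega t}\rho(\omega)\,d\omega$. We call $X$ *admissible* if $r\ge0$ and $\rho$ extends to a zero-free holomorphic function on a strip $|\operatorname{Im}\omega|<\gamma_0$, with $\rho'/\rho$ bounded there. Every sufficiently small $\gamma\in(0,\gamma_0)$ then satisfies
$$|\rho(\omega\pm i\gamma)-\rho(\omega)|\le\tfrac12\rho(\omega),\qquad\omega\in\mathbb R.\tag{1.4}$$

**Theorem 1.3 (Pure exponential persistence).** *Let $X$ be admissible and let $\gamma\in(0,\gamma_0)$ satisfy (1.4). There are $\theta,C_X\in(0,\infty)$ such that, as $T\to\infty$,*
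$$p(T):=\mathbb P\{X\ge0\text{ on }[0,T]\}=C_Xe^{-\theta T}\bigl(1+O(e^{-\gamma T/3})\bigr).$$

For the sech process, $\rho(\omega)=\operatorname{sech}\pi\omega$ and
$$\rho(\omega)/\rho(\omega\pm i\gamma)=\cos\pi\gamma\pm i\tanh\pi\omega\,\sin\pi\gamma.$$
Hence $\gamma=1/8$ is allowed, since $(\pi/8)/\cos(\pi/8)<1/2$.

The covariance $\operatorname{sech}^{d/2}(t/2)$ has spectral density proportional to $|\Gamma(d/4+i\omega)|^2$, and it is admissible by Stirling's formula. It describes, in logarithmic time, the heat equation on $\mathbb R^d$ started from white noise. Thus persistence for the heat equation follows a pure power law in every dimension. The theorem does not cover the covariance $e^{-t^2}$ or band-limited processes.

The next result concerns a fixed barrier, which breaks scale invariance at one end.

**Theorem 1.4 (One-sided exit of fractional Brownian motion).** *Let $B$ be a standard fractional Brownian motion with Hurst index $H\in(0,1)$. There are $C_H,\delta_H\in(0,\infty)$ such that, as $T\to\infty$,*
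$$\mathbb P\Bigl\{\max_{[0,T]}B\le1\Bigr\}=C_H\,T^{H-1}\bigl(1+O(T^{-\delta_H})\bigr).$$

By self-similarity, $\mathbb P\{\max_{[0,1]}B\le\varepsilon\}\sim C_H\varepsilon^{1/H-1}$ as $\varepsilon\downarrow0$.

### 1.4. Earlier work and mathematical context

The closest predecessor of Theorem 1.1 is [7], whose hypotheses we keep. The reduction to four sech processes by strong approximation also comes from that paper. Dembo and Mukherjee [6] treated other variance profiles and the heat equation. Ghosal and Mukherjee [10] obtained the exponent under a finite variance assumption. These results have logarithmic precision. We are not aware of an earlier determination of the order of the probability up to constants, even for Gaussian coefficients.

The value $3/16$ was found by Poplavskyi and Schehr [15]. Its proof in [9] uses the Pfaffian structure of the real zeros of the Gaussian power series [13]. That proof also gives the constant in Theorem 1.3 for the sech process, with an $o(1)$ remainder. It concerns the infinite Gaussian series, so it sees neither the finite degree nor a general coefficient law.

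The study of $p(T)$ goes back to Slepian [19]. Feldheim, Feldheim and Mukherjee [8] proved that the exponent $\theta$ exists for a much wider class of processes than ours. Theorem 1.3 adds the constant and an exponentially small error.

For fractional Brownian motion, Molchan [14] proved that
$$\mathbb P\Bigl\{\max_{[0,T]}B\le1\Bigr\}=T^{H-1+o(1)}.\tag{1.5}$$
Aurzada [2] and Aurzada, Guillotin-Plantard and Pène [3] narrowed the gap between the bounds to powers of $\log T$; see also the survey [4]. We know of no earlier asymptotic equivalent for $H\ne1/2$. The exponents in (1.2) and (1.5) are inputs to our proofs.

The covariance representation used below is due to Helffer and Sjöstrand [11, 18], who combined it with exponential weights to study convex lattice models. Conjugation of a resolvent by such weights originates with Combes and Thomas [5]. Log-concavity in the level of a barrier is also used in [8].

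### 1.5. Proof strategy and organization

We take the following scheme from [1, Sections 4–5]. One passes to a homogeneous model in the logarithmic scale variable, proves exponential decay of a resolvent in that variable, and separates the two end contributions.

Here the resolvent is that of the Helffer–Sjöstrand operator of the conditioned Gaussian law. A barrier adds to this operator a term that is arbitrarily large, but nonnegative and diagonal in the scale variable. This term commutes with exponential weights and can be discarded. The inverse covariance is also unbounded, so we measure the effect of the weights relative to the covariance itself. Condition (1.4) makes this effect small.

Section 2 proves the decoupling estimate. Section 3 proves Theorems 1.3 and 1.4. Section 4 reduces the polynomial problem to four sech processes and two end conditions. Section 5 separates these conditions and proves Theorem 1.1.

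## 2. Scale decoupling under a barrier

Let $X_1,\ldots,X_J$ be independent copies of an admissible process, and fix $\gamma$ as in (1.4). We will need only $J=1$ and $J=4$. Let $\mathcal H$ be the closed linear span of the variables $X_j(t)$ in $L^2(\mathbb P)$.

### 2.1. Barrier events and changes of level

An *envelope* is a random variable $Z=\inf_i(V_i+c_i)$, where the family is countable, $V_i\in\mathcal H$ and $c_i\in\mathbb R$. The $V_i$ are its *generators*. By continuity of paths,
$$Y_I:=\min_j\min_{t\in I}X_j(t)$$
is an envelope for each compact interval $I$.

A *barrier event* is an event $A=\{Z\ge0\}$ of positive probability such that every generator of $Z$ is a value $X_j(t)$. We write $\mathbb P_A$, $\mathbb E_A$ and $\operatorname{Cov}_A$ for conditioning on $A$.

If every generator of $Z$ has nonnegative covariance with every generator of $Z'$, Slepian's inequality [19] gives
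$$\mathbb P\{Z\ge0,\ Z'\ge0\}\ge\mathbb P\{Z\ge0\}\,\mathbb P\{Z'\ge0\}.\tag{2.1}$$
By continuity, $\mathbb P\{Y_I\ge1\}>0$ when $I$ is short enough. Repeated use of (2.1) therefore gives, for every $I$ and every barrier event $A$,
$$\mathbb P_A\{Y_I\ge1\}\ge\mathbb P\{Y_I\ge1\}\ge e^{-C(1+|I|)}.\tag{2.2}$$

**Lemma 2.1.** *Let $A$ be a barrier event and $Z$ an envelope with $\mathbb P_A\{Z\ge1\}\ge e^{-\Lambda}$, where $\Lambda\ge1$. Then $\mathbb P_A\{|Z|\le\varepsilon\}\le4\Lambda\varepsilon$ for all $\varepsilon>0$. In particular,*
$$\mathbb P_A\{|Y_I|\le\varepsilon\}\le C(1+|I|)\varepsilon.\tag{2.3}$$

*Proof.* Put $\lambda(y)=-\log\mathbb P_A\{Z\ge y\}$. Prékopa's theorem [16] states that marginals of log-concave functions are log-concave. It shows that $\lambda$ is convex when both families of generators are finite, and the countable case follows by a monotone limit.

The function $\lambda$ is nonnegative and nondecreasing, with $\lambda(1)\le\Lambda$. Its slope on $(-\infty,1/2]$ is therefore at most $2\Lambda$, so $e^{-\lambda}$ is $2\Lambda$-Lipschitz there. This proves the bound for $\varepsilon<1/2$, and it is trivial otherwise. The last assertion follows from (2.2). ∎

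### 2.2. The weighted resolvent estimate

We use the Helffer–Sjöstrand formula [11, 18] in the following form. Let $\mu$ be a probability measure on $\mathbb R^q$ with density $e^{-U}$, where $U$ is smooth and its Hessian is bounded above and below by positive constants. Let $\mathcal L\ge0$ be the self-adjoint operator on $L^2(\mu)$ with quadratic form $\int|\nabla f|^2d\mu$. For bounded smooth $f,g$ with bounded gradients,
$$\operatorname{Cov}_\mu(f,g)=\bigl\langle\nabla f,(\mathcal L\otimes\mathrm{Id}+\nabla^2U)^{-1}\nabla g\bigr\rangle_{L^2(\mu;\mathbb R^q)}.\tag{2.4}$$

**Lemma 2.2.** *Let $K$ be a positive definite matrix, and write $|z|_K^2=z\cdot Kz$. Let $E$ be a positive diagonal matrix such that $K_E=EKE^{-1}$ satisfies*
$$|z'\cdot(K_E-K)z|\le\tfrac12|z'|_K|z|_K,\qquad z,z'\in\mathbb R^q.\tag{2.5}$$
*Let $\mu$ have density proportional to $\exp(-\frac12x\cdot K^{-1}x-\sum_iw_i(x_i))$, where each $w_i$ is smooth and convex with bounded second derivative. Then, for $f,g$ as above,*
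$$|\operatorname{Cov}_\mu(f,g)|\le\tfrac92\,\sup_x|E^{-1}\nabla f(x)|_K\;\sup_x|E\nabla g(x)|_K.$$

*Proof.* The operator $\mathsf D=\mathcal L\otimes\mathrm{Id}+\operatorname{diag}(w_i''(x_i))$ is nonnegative and commutes with $E$. Put
$$v=(\mathsf D+K^{-1})^{-1}\nabla g,\qquad z=EK^{-1}v.$$
Then $Ev=K_Ez$ and $\mathsf DEv+z=E\nabla g$. Pair the last identity with $Ev$ and discard $\langle\mathsf DEv,Ev\rangle\ge0$. This gives
$$\langle z,K_Ez\rangle\le\langle E\nabla g,K_Ez\rangle.$$
Write $\|z\|_K^2=\int|z|_K^2\,d\mu$. By (2.5), the left side is at least $\frac12\|z\|_K^2$, and the right side is at most $\frac32\|E\nabla g\|_K\|z\|_K$. Hence $\|z\|_K\le3\|E\nabla g\|_K$. Finally, (2.4) and (2.5) give
$$|\operatorname{Cov}_\mu(f,g)|=|\langle E^{-1}\nabla f,K_Ez\rangle|\le\tfrac32\|E^{-1}\nabla f\|_K\|z\|_K.\qquad∎$$

The constant depends neither on the dimension nor on the $w_i$. We can therefore pass to hard barriers and to the continuum.

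Since $\rho>0$, the variables $X_j(t)$ are linearly independent. For a finite sum $V=\sum_ic_iX_{j_i}(t_i)$ and $\beta\in\mathbb R$, set
$$\|V\|_\beta=\Bigl\|\sum_ic_ie^{\beta t_i}X_{j_i}(t_i)\Bigr\|_{L^2(\mathbb P)}.$$
For $V\in\mathcal H$, let $[V]_\beta\in[0,\infty]$ be the infimum of $\liminf_k\|V_k\|_\beta$ over sequences of finite sums $V_k\to V$ in $L^2(\mathbb P)$. This quantity is subadditive, and $[X_j(t)]_\beta\le e^{\beta t}$.

**Theorem 2.3 (Scale decoupling).** *Let $A$ be a barrier event. Let $\mathbf U=(U_i)$ and $\mathbf V=(V_i)$ be finite families in $\mathcal H$. Let $F,G$ be $[0,1]$-valued functions that are Lipschitz for the maximum norm. Then*
$$|\operatorname{Cov}_A(F(\mathbf U),G(\mathbf V))|\le\tfrac92\operatorname{Lip}(F)\operatorname{Lip}(G)\,\max_i[U_i]_\gamma\,\max_i[V_i]_{-\gamma},$$
*whenever the two maxima are finite.*

*Proof.* Since $\mathbb P(A)>0$, convergence in $L^2(\mathbb P)$ implies convergence in $L^2(\mathbb P_A)$. It is therefore enough to treat finite sums $U_i,V_i$, with $\|\cdot\|_{\pm\gamma}$ in place of $[\cdot]_{\pm\gamma}$. By bounded convergence, we may assume that $A$ involves finitely many inequalities $X_j(t)\ge c$. By mollification, we may assume that $F$ and $G$ are smooth.

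Choose a smooth convex function $w$ with bounded second derivative that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. Replace the indicator of each inequality by $\exp(-\lambda w(c-X_j(t)))$. As $\lambda\to\infty$, these weights converge boundedly to the indicators.

Let $x=(X_{j_i}(t_i))_{i\le q}$ list the distinct values that now occur, and let $K$ be its covariance matrix. The weighted law of $x$ has the form required in Lemma 2.2. Take $E=\operatorname{diag}(e^{-\gamma t_i})$.

Admissibility gives $|\rho(\omega+iy)|\le C\rho(\omega)$ for $|y|\le\gamma$. Also $\rho(\omega)\to0$ at infinity, because $\rho$ is integrable and $\log\rho$ is Lipschitz. A shift of contour yields
$$e^{-\gamma t}r(t)=\int e^{i\omega t}\rho(\omega-i\gamma)\,d\omega.$$
With $\widehat z_j(\omega)=\sum_{l:\,j_l=j}z_le^{i\omega t_l}$, we obtain
$$z'\cdot(K_E-K)z=\sum_j\int\widehat{z'}_j\,\overline{\widehat z_j}\,\bigl(\rho(\omega-i\gamma)-\rho(\omega)\bigr)\,d\omega.$$
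Thus (1.4) and the Cauchy–Schwarz inequality give (2.5).

Write $U_i=u_i\cdot x$ and $f(x)=F(\mathbf U)$. Then $\nabla f=\sum_i(\partial_iF)u_i$, where $\sum_i|\partial_iF|\le\operatorname{Lip}(F)$ and $|E^{-1}u_i|_K=\|U_i\|_\gamma$. Hence $|E^{-1}\nabla f|_K\le\operatorname{Lip}(F)\max_i\|U_i\|_\gamma$. The same argument applies to $G(\mathbf V)$ with the opposite weight. Lemma 2.2 completes the proof. ∎

### 2.3. Decoupling of distant envelopes

Put $\chi(y)=\min\{1,\max\{0,y\}\}$. If an envelope $Z$ has finitely many generators, $\chi(Z/\varepsilon)$ is an $\varepsilon^{-1}$-Lipschitz function of them. By bounded convergence, Theorem 2.3 applies to $\chi(Z/\varepsilon)$ for every envelope, with a supremum over its generators.

**Corollary 2.4.** *Let $A$ be a barrier event, and let $Z,Z'$ be envelopes with generators $(U_i)$ and $(V_i)$. Suppose that $\mathbb P_A\{Z\ge1\}$ and $\mathbb P_A\{Z'\ge1\}$ are at least $e^{-\Lambda}$, where $\Lambda\ge1$. If $\sup_i[U_i]_\gamma\,\sup_i[V_i]_{-\gamma}\le\kappa$ with $\kappa>0$, then*
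$$|\operatorname{Cov}_A(\mathbf 1_{\{Z\ge0\}},\mathbf 1_{\{Z'\ge0\}})|\le13\Lambda\kappa^{1/3}.$$

*Proof.* By Lemma 2.1, replacing the indicators by $\chi(Z/\varepsilon)$ and $\chi(Z'/\varepsilon)$ changes the covariance by at most $8\Lambda\varepsilon$. Theorem 2.3 bounds the new covariance by $\frac92\kappa\varepsilon^{-2}$. Take $\varepsilon=\kappa^{1/3}$. ∎

## 3. Finite parts for stationary and self-similar processes

In this section $J=1$. Decoupling of the two ends controls a second difference of the logarithmic persistence probability. The following lemma turns this control into an expansion.

**Lemma 3.1.** *Let $\ell$ be a nonincreasing real function. Suppose that, for some $\delta>0$, all large $T$ and all $s,s'\in[0,1]$,*
$$|\ell(T+s+s')-\ell(T+s)-\ell(T+s')+\ell(T)|\le Ce^{-\delta T}.$$
*Then $\ell(T)=-\theta T+c+O(e^{-\delta T})$ for some $\theta\ge0$ and $c\in\mathbb R$.*

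*Proof.* Summing over steps of length at most one gives $\ell(T+s)-\ell(T)=d(s)+O(e^{-\delta T})$, uniformly in $s\in[0,1]$, for some function $d$. This function is nonincreasing, and $d(s+s')=d(s)+d(s')$ when $s+s'\le1$. Hence $d(s)=-\theta s$. The increments of $\ell(T)+\theta T$ over such steps are then $O(e^{-\delta T})$. A second summation proves the claim. ∎

### 3.1. Stationary processes

*Proof of Theorem 1.3.* Take $A=\{Y_{[0,T]}\ge0\}$, $Z=Y_{[-s,0]}$ and $Z'=Y_{[T,T+s']}$, where $s,s'\in[0,1]$. By (2.2), Corollary 2.4 applies with bounded $\Lambda$ and $\kappa=e^{-\gamma T}$. Stationarity gives
$$\frac{p(T+s+s')}{p(T)}=\frac{p(T+s)}{p(T)}\cdot\frac{p(T+s')}{p(T)}+O(e^{-\gamma T/3}).$$
Each ratio is at least $p(2)>0$ by (2.1). Thus Lemma 3.1 applies to $\log p$. A stationary Gaussian process with a spectral density is ergodic, so $p(T)\to0$ and $\theta>0$. ∎

### 3.2. Fractional Brownian motion

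**Lemma 3.2.** *The process $X(t)=e^{-Ht}B(e^t)$ is admissible.*

*Proof.* The process is stationary by self-similarity. Its covariance is nonnegative because $|u-v|^{2H}\le u^{2H}+v^{2H}$ for $u,v>0$. We use the representation
$$B(u)=c\int_0^\infty y^{-H-1/2}\bigl[(1-\cos uy)\,dW(y)+\sin uy\,dW'(y)\bigr],$$
with independent Brownian motions $W,W'$. For $-1<\operatorname{Re}z<0$, the Mellin transforms of $1-\cos y$ and $\sin y$ are $-\Gamma(z)\cos(\pi z/2)$ and $\Gamma(z)\sin(\pi z/2)$. Plancherel's theorem in $\log y$ gives the known formula
$$\rho(\omega)=c'\cosh(\pi\omega)\,\Gamma(-H+i\omega)\,\Gamma(-H-i\omega).$$
This function is holomorphic and zero-free for $|\operatorname{Im}\omega|<\min\{H,1-H\}$. With $\psi=\Gamma'/\Gamma$, its logarithmic derivative is
$$\pi\tanh\pi\omega+i\psi(-H+i\omega)-i\psi(-H-i\omega).$$
Since $\psi(z)=\log z+o(1)$ as $z\to\infty$ in vertical strips, this is bounded on every smaller strip. ∎

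*Proof of Theorem 1.4.* By symmetry, it is enough to study $\Pi(L)=\mathbb P\{B\ge-1\text{ on }[0,e^L]\}$. Inequality (2.1) gives
$$\Pi(L+s)\ge\Pi(L)\,p(s),\qquad s\ge0.\tag{3.1}$$
Since $\Pi(L)\to1$ as $L\to-\infty$, the function $\Pi$ is positive. Hence
$$A=\{X(t)\ge-e^{-Ht}\text{ for all }t\le L\}$$
is a barrier event, of probability $\Pi(L)$.

Let $L$ be large, fix $s,s'\in[0,1]$, and put $h=e^{-Hs}$. Self-similarity gives
$$\frac{\Pi(L+s+s')}{\Pi(L)}=\mathbb P_A\{B\ge-h\text{ on }[0,e^{L+s'}]\}.\tag{3.2}$$
Set $\tau=\gamma L/(2H+2\gamma)$ and $\varepsilon=e^{-H\tau}$, and define
$$Z=\frac2h\inf_{t\le\tau}\bigl(h+e^{Ht}X(t)\bigr),\qquad Z'=Y_{[L,L+s']}.$$

By (2.3), outside a set of $\mathbb P_A$-probability $O(L\varepsilon)$ we have $|Y_{[\tau,L]}|>\varepsilon$ and $|Z'|>\varepsilon$. On $A$, the first inequality forces $B>0$ on $[e^\tau,e^L]$. Under the second, $B\ge-h$ on $[e^L,e^{L+s'}]$ exactly when $Z'\ge0$. Thus
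$$\frac{\Pi(L+s+s')}{\Pi(L)}=\mathbb P_A\{Z\ge0,\ Z'\ge0\}+O(L\varepsilon).$$
In the same way, $\Pi(L+s)/\Pi(L)$ and $\Pi(L+s')/\Pi(L)$ equal $\mathbb P_A\{Z\ge0\}$ and $\mathbb P_A\{Z'\ge0\}$, respectively, up to $O(L\varepsilon)$.

The event $\{Z\ge1\}$ contains $\{B\ge-h/2\text{ on }[0,e^L]\}$. By self-similarity and (3.1), its $\mathbb P_A$-probability is at least $p(1+H^{-1}\log2)$. Corollary 2.4 therefore applies with bounded $\Lambda$ and
$$\kappa=Ce^{(H+\gamma)\tau}e^{-\gamma L}=Ce^{-\gamma L/2}.$$
All three ratios are bounded below by (3.1). Hence $\log\Pi$ satisfies the hypothesis of Lemma 3.1, and $\Pi(L)=C_He^{-\vartheta L}(1+O(e^{-\delta_HL}))$ for some $\vartheta\geq0$. Molchan's theorem (1.5) gives $\vartheta=1-H$. ∎

## 4. Reduction to four stationary processes

We now turn to the polynomial. Let $\nu$ be large and let $n\in[\nu,2\nu]$ be even. Put
$$M=\nu^{1/1000},\qquad N=M^{12},\qquad t_-=\log N,\qquad t_+=t_+(n)=\log(n/M),$$
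and let $m$ be the least even integer with $m\ge N^2$. The parameters $M,N,m$ do not depend on $n$.

Fix $k_0<m$ and a Borel function $\varphi:\mathbb R^{k_0+1}\to[0,1]$. We study
$$P_n:=\mathbb E\bigl[\varphi(a_0,\ldots,a_{k_0})\,\mathbf 1_{\{f_n>0\text{ on }\mathbb R\setminus\{0\}\}}\bigr].$$
From now on, constants depend only on the law of $a_0$.

### 4.1. Coupling with Brownian motions

We use four labels $j=(i,\sigma)\in\{0,1\}\times\{\pm1\}$, and write $j^*=(1-i,\sigma)$. For $u\ge0$, put
$$f^{(0,\sigma)}(u)=\sum_{k=0}^n\sigma^ka_ke^{-ku},\qquad f^{(1,\sigma)}(u)=\sum_{k=0}^n\sigma^ka_{n-k}e^{-ku}.$$
Since $n$ is even, $f_n>0$ on $\mathbb R\setminus\{0\}$ exactly when all four functions are positive on $[0,\infty)$.

We use Sakhanenko's strong approximation theorem [17]. For each $p>2$ and $l\geq1$, independent copies $\zeta_1,\ldots,\zeta_l$ of $a_0$ can be coupled with independent standard Gaussian variables $\zeta'_1,\ldots,\zeta_l'$ so that
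$$\mathbb E\max_{k\le l}\Bigl|\sum_{i\le k}(\zeta_i-\zeta_i')\Bigr|^p\le C_p\,l\,\mathbb E|a_0|^p.\tag{4.1}$$

**Lemma 4.1.** *One can construct independent copies $b_{i,k}$ of $a_0$, for $i\in\{0,1\}$ and $0\le k\le2\nu$, together with four independent Brownian motions $W=(W_j)$, with the following properties. Write $S_{(i,\sigma)}(v)=\sum_{k<v}\sigma^kb_{i,k}$.*

1. *There is an event $\mathcal G$ of probability $1-O(\nu^{-2})$ on which all $|b_{i,k}|\le M$, all $|S_j(v)-W_j(v)|\le M$ for $v\le2\nu$, and all $|W_j(v)|\le\nu+v$ for $v\ge0$.*
2. *Let $\mathbf U\in\mathbb R^{2m}$ list the increments $W_j(2l+2)-W_j(2l)$, $0\le l<m/2$. Given $\mathbf U$, the family $(b_{i,k})_{k<m}$ is independent of $W$.*

*Proof.* For each $i$, split the sequence $(b_{i,k})$ by the parity of $k$. Split each part again according to whether $k<m$. Apply (4.1) with $p=3000$ independently to these eight blocks.

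For each $i$ and each parity, concatenate the Gaussian variables. Extend their partial sums to a Brownian motion using independent bridges and an independent continuation. Call these motions $B_i^{\rm e}$ and $B_i^{\rm o}$, and set
$$W_{(i,\sigma)}(v)=B_i^{\rm e}(v/2)+\sigma B_i^{\rm o}(v/2).$$
These are independent standard Brownian motions.

The vector $\mathbf U$ is an invertible linear image of the Gaussian variables in the blocks with $k<m$. This gives the second assertion. The first follows from Markov's inequality, the identity $\nu M^{-3000}=\nu^{-2}$, and Gaussian tail bounds. ∎

We realize the coefficients as $a_k=b_{0,k}$ for $k\le n/2$ and $a_{n-k}=b_{1,k}$ for $k<n/2$. Let $X_j$ be the sech process (1.1) built from $W_j$. We apply Section 2 with $J=4$ and $\gamma=1/8$. The exponentials $e^{-uv}$ span a dense subspace of $L^2(0,\infty)$, so $\mathcal H$ contains all Wiener integrals of $W$.

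The finite degree is described by
$$V_j(\lambda)=\frac1{\sqrt n}\int_0^{n/2}e^{-\lambda v/n}\,dW_j(v)+\frac1{\sqrt n}\int_0^{n/2}e^{-\lambda(n-v)/n}\,dW_{j^*}(v),$$
$$Z_n=\min_j\min_{0\le\lambda\le M}V_j(\lambda).$$

**Lemma 4.2.** *On $\mathcal G$, with $u=e^{-t}$,*
$$|\sqrt{2u}\,f^{j}(u)-X_j(t)|\le C_1Me^{-t/2},\qquad t\le t_+,\tag{4.2}$$
$$|n^{-1/2}f^{j}(\lambda/n)-V_j(\lambda)|\le C_1Mn^{-1/2},\qquad\lambda\ge0.\tag{4.3}$$
*Moreover, every barrier event $A$ satisfies*
$$\mathbb P_A\{Z_n\ge1\}\ge e^{-CM^2}.\tag{4.4}$$

*Proof.* Let $\widetilde W_j=W_j$ on $[0,n/2]$. On $[n/2,n]$, set
$$\widetilde W_j(v)=W_j(n/2)+W_{j^*}(n/2)-W_{j^*}(n-v),$$
and keep $\widetilde W_j$ constant after $n$. Then $\widetilde W_j$ is a Brownian motion on $[0,n]$, and $V_j(\lambda)=n^{-1/2}\int_0^ne^{-\lambda v/n}\,d\widetilde W_j$.

Let $\widetilde S_j(v)$ be the sum of the coefficients of $e^{-ku}$ in $f^j$ over $k<v$. Since $\sigma^{n-k}=\sigma^k$, we have $\sup_v|\widetilde S_j-\widetilde W_j|\le CM$ on $\mathcal G$. For $u>0$,
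$$f^j(u)=u\int_0^\infty e^{-uv}\widetilde S_j(v)\,dv,\qquad\int_0^ne^{-uv}\,d\widetilde W_j=u\int_0^\infty e^{-uv}\widetilde W_j(v)\,dv.$$
This proves (4.3), the case $\lambda=0$ following by continuity. If $u\ge M/n$, replacing $\widetilde W_j$ by $W_j$ in the last integral costs at most
$$Cu\int_{n/2}^\infty ve^{-uv}\,dv\le Cne^{-M/2}\le1.$$
This proves (4.2).

Write $n^{-1/2}\widetilde W_j(nv)=vg+\beta(v)$ for $0\le v\le1$, where $g$ is standard Gaussian and $\beta$ is an independent Brownian bridge. If $g\ge4M$ and $\sup|\beta|\le1$, integration by parts gives $V_j(\lambda)\ge g/(2M)-1\ge1$ on $[0,M]$. This event has probability at least $e^{-CM^2}$. All the variables $V_j(\lambda)$ and $X_j(t)$ have nonnegative Wiener kernels, so (2.1) gives (4.4). ∎

### 4.2. Truncation to the first and last coefficients

For $u\ge1/N$ we keep the original coefficients. We show that only the first and last $m$ of them matter, even when their law has atoms. The proof uses a lacunary choice of indices, a familiar device in small-ball estimates; compare [20].

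Put $I=\{x:0<|x|\le e^{-1/N}\}$ and $Q_i(x)=\sum_{k<m}b_{i,k}x^k$. Let $\mathcal U$ be the event that $Q_0$ and $Q_1$ are positive on $I$.

**Lemma 4.3.** *Outside an event of probability $O(\nu^{-2})$, the event $\mathcal U$ holds exactly when all four $f^j$ are positive on $[1/N,\infty)$.*

*Proof.* On $\mathcal G$, the omitted terms sum to at most $2MNx^m$ in absolute value for $x\in I$. It is therefore enough to bound, for $Q=Q_i$, the probability of
$$D=\{Q+2MNx^m>0\text{ on }I\}\setminus\{Q-2MNx^m>0\text{ on }I\}.$$

Choose $c_0\in(0,1)$ such that $\pi_0:=\mathbb P\{c_0\le|a_0-a_1|\le1/c_0\}>0$. Let $d$ be the least even integer with $e^{-d/N}\le c_0^2/4$. Let $\mathcal K$ be the set of positive multiples of $d$ that do not exceed $m/2$. Then $|\mathcal K|\ge cN$.

For each $k\in\mathcal K$, generate the coefficient of $x^k$ by drawing two independent copies and choosing between them with a fair coin. Call $k$ active if the distance between the copies lies in $[c_0,1/c_0]$. Condition on everything except the coins at active indices.

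Consider two different outcomes of these coins, and let $k$ be the first index where they differ. All indices in $\mathcal K$ are even. In one of the two orders, the resulting polynomials $Q',Q''$ satisfy, on $I$,
$$Q''-Q'\ge c_0x^k-c_0^{-1}x^k\sum_{l\ge1}(c_0^2/4)^l\ge\frac{c_0}2x^k\ge\frac{c_0}2e^{N/2}x^m\ge4MNx^m.$$
Hence at most one outcome lies in $D$. Each index is active independently with probability $\pi_0$, so
$$\mathbb P(D)\le(1-\pi_0/2)^{|\mathcal K|}=O(\nu^{-2}).\qquad∎$$

### 4.3. The reduced probability

By Lemma 4.1, there is a Borel function $\Phi:\mathbb R^{2m}\to[0,1]$ such that
$$\mathbb E[\varphi\,\mathbf 1_{\mathcal U}\mid W]=\Phi(\mathbf U).$$
It depends on $\nu$ and $\varphi$, but not on $n$. We will not need any regularity of $\Phi$.

Put $Y=Y_{[t_-,t_+]}$ and $A_n=\{Y\ge0\}$. Since $t_+-t_-=\log(n/M^{13})$, Theorem 1.3 and (1.2) give
$$\mathbb P(A_n)=C_X^4M^{39/4}n^{-3/4}\bigl(1+O(M^{-16})\bigr).\tag{4.5}$$

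**Proposition 4.4.** *Uniformly in $n$ and $\varphi$,*
$$P_n=\mathbb P(A_n)\,\mathbb E_{A_n}\bigl[\Phi(\mathbf U)\mathbf 1_{\{Z_n\ge0\}}\bigr]+O(n^{-3/4}M^{-1}).$$

*Proof.* The main term is the expectation of $\varphi$ over $\mathcal U\cap A_n\cap\{Z_n\ge0\}$. We compare this event with positivity of all $f^j$. We work on $\mathcal G$ and outside the exceptional set of Lemma 4.3.

Put $\varepsilon_1=C_1M^{-5}$ and $\varepsilon_2=C_1Mn^{-1/2}$. By (4.2) and (4.3), the two events can differ only in the following cases:

- (a) $\mathcal U$ holds and $|Y|\le\varepsilon_1$;
- (b) $A_n$ holds and $|Z_n|\le\varepsilon_2$.

In case (a), all $f^j$ are positive on $[1/N,\infty)$. Hence (4.2) shows that the barrier event
$$A'=\{Y'\ge-C_1/M\},\qquad Y'=Y_{[4\log M,\,t_+]},$$
occurs. By (2.3), $\mathbb P_{A'}\{Y'<0\}\le1/2$ for large $\nu$. Theorem 1.3 then gives
$$\mathbb P(A')\le2p\bigl(\log(n/M^5)\bigr)^4\le CM^{15/4}n^{-3/4}.$$
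A second application of (2.3) bounds the probability of case (a) by
$$\mathbb P(A')\,\mathbb P_{A'}\{|Y|\le\varepsilon_1\}\le Cn^{-3/4}M^{-5/4}\log\nu.$$

By Lemma 2.1, (4.4) and (4.5), case (b) has probability at most $CM^{13}n^{-5/4}$. Both bounds are $O(n^{-3/4}M^{-1})$. ∎

## 5. Two-end decoupling and exact asymptotics

The end conditions in Proposition 4.4 involve Wiener integrals that are not values of the $X_j$. We first bound their weighted norms. We then smooth $\Phi$ by small translations of $W$ and apply Theorem 2.3.

### 5.1. Weighted norms of Wiener integrals

Write $\widehat\phi(\tau)=\int_0^\infty e^{-i\tau v}\phi(v)\,dv$.

**Lemma 5.1.** *For real $\phi\in L^2(0,\infty)$ and $|\beta|<1$,*
$$\Bigl[\int\phi\,dW_j\Bigr]_\beta^2\le\frac1{2\pi}\int_{\mathbb R}|\tau|^{-2\beta}|\widehat\phi(\tau)|^2\,d\tau.\tag{5.1}$$
*Consequently, every coordinate $U$ of $\mathbf U$ and every $\lambda\ge0$ satisfy*
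$$[U]_\gamma\le C,\qquad[V_j(\lambda)]_{-\gamma}\le Cn^{-\gamma}.\tag{5.2}$$

*Proof.* Let $h$ be bounded and holomorphic on $\operatorname{Re}u>0$, and real on the positive axis. By the Paley–Wiener theorem, multiplication of Laplace transforms by $h$ defines a bounded operator on $L^2(0,\infty)$. Let $\mathsf T_h$ be its adjoint. Then $\mathsf T_he^{-u\,\cdot}=h(u)e^{-u\,\cdot}$ for $u>0$. Also, $\mathsf T_h$ is the Fourier multiplier $\overline{h(i\tau)}$ followed by restriction to $(0,\infty)$. Therefore
$$\|\mathsf T_h\phi\|_2^2\le\frac1{2\pi}\int|h(i\tau)|^2|\widehat\phi(\tau)|^2\,d\tau.\tag{5.3}$$

Take
$$h_\varepsilon(u)=\frac u{(u+\varepsilon)(1+\varepsilon u)},\qquad g_\varepsilon(u)=u^{-\beta}h_\varepsilon(u).$$
Both functions are bounded, and $|h_\varepsilon|\le1$. Let $\phi_k\to\phi$ be finite sums of exponentials. Then the $\mathsf T_{h_\varepsilon}\phi_k$ are finite sums of exponentials converging to $\mathsf T_{h_\varepsilon}\phi$. Since $e^{\beta t}=u^{-\beta}$,
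$$\Bigl\|\int\mathsf T_{h_\varepsilon}\phi_k\,dW_j\Bigr\|_\beta=\|\mathsf T_{g_\varepsilon}\phi_k\|_2\longrightarrow\|\mathsf T_{g_\varepsilon}\phi\|_2.$$
By (5.3), the square of this limit is at most the right side of (5.1). Applying (5.3) to $h_\varepsilon-1$ shows that $\mathsf T_{h_\varepsilon}\phi\to\phi$ as $\varepsilon\downarrow0$. A diagonal choice proves (5.1).

The kernel of $U$ is the indicator of an interval of length two. Its Fourier transform is bounded by $C/(1+|\tau|)$. Each of the two kernels in $V_j(\lambda)$ has the form $n^{-1/2}k(v/n)$, where $k$ is supported on $[0,1/2]$ and is monotone there, with values in $[0,1]$. Hence $|\widehat k(\tau)|\le C/(1+|\tau|)$, uniformly in $\lambda$. Since $\gamma<1/2$, (5.1) and scaling give (5.2). ∎

### 5.2. Translations and separation of the ends

For $y\in L^2((0,\infty);\mathbb R^4)$, put $W^y(v)=W(v)+\int_0^vy$. The variables $X_j(t)$ and $V_j(\lambda)$ are defined pathwise by integration by parts. Their kernels have norm at most one, so each changes by at most $\|y\|_2$ under this translation.

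**Lemma 5.2.** *For every Borel functional $F$ with values in $[0,1]$,*
$$|\mathbb E_{A_n}F(W^y)-\mathbb E_{A_n}F(W)|\le C\|y\|_2\log\nu.$$

*Proof.* Put $\varepsilon=\|y\|_2$ and $q=\log\nu$. We may assume that $\varepsilon q$ is smaller than a fixed small constant. Let $A^-=\{Y\ge-\varepsilon\}$. By (2.3),
$$\mathbb P\{|Y|\le\varepsilon\}\le C\varepsilon q\,\mathbb P(A^-),$$
and hence $\mathbb P(A^-)\le2\mathbb P(A_n)$.

Let $R=\exp(\int y\cdot dW-\varepsilon^2/2)$. The Cameron–Martin formula gives
$$\mathbb E[F(W^y)\mathbf 1_{A_n}(W)]=\mathbb E[F(W)\mathbf 1_{A_n}(W^{-y})R].$$
Moreover,
$$|\mathbf 1_{A_n}(W^{-y})R-\mathbf 1_{A_n}(W)|\le\mathbf 1_{A^-}|R-1|+\mathbf 1_{\{|Y|\le\varepsilon\}}.$$
Gaussian moment bounds give $\|R-1\|_{L^q}\le C\varepsilon\sqrt q$. By (4.5), $\mathbb P(A^-)^{-1/q}\le C$. Hölder's inequality therefore gives
$$\mathbb E[\mathbf 1_{A^-}|R-1|]\le C\varepsilon\sqrt q\,\mathbb P(A_n).$$
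Combine these estimates and divide by $\mathbb P(A_n)$. ∎

**Proposition 5.3 (Two-end decoupling).** *Let $s\in[0,1]$. Let $\Psi$ be either $\Phi(\mathbf U)$ or the indicator of $\{Y_{[t_--s,t_-]}\ge0\}$. Let $Z$ be either $Z_n$ or $Y_{[t_+,t_++s]}$. Then*
$$|\operatorname{Cov}_{A_n}(\Psi,\mathbf 1_{\{Z\ge0\}})|\le CM^{-16}.$$

*Proof.* By (2.2) and (4.4), both choices of $Z$ satisfy $\mathbb P_{A_n}\{Z\ge1\}\ge e^{-CM^2}$. By (5.2) and the definition of $t_+$, their generators satisfy $[V]_{-\gamma}\le C(M/\nu)^{1/8}$.

If $\Psi$ is the indicator, Corollary 2.4 gives the bound $CM^2(M^{13}/\nu)^{1/24}$, which is sufficient.

Now let $\Psi=\Phi(\mathbf U)$ and $\varepsilon=\nu^{-1/24}$. Let $\Phi_\varepsilon(x)$ be the average of $\Phi(x+z)$ over $z\in[-\varepsilon,\varepsilon]^{2m}$. It is $(2\varepsilon)^{-1}$-Lipschitz in each coordinate, so $\operatorname{Lip}(\Phi_\varepsilon)\le m/\varepsilon$.

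The translation $\mathbf U\mapsto\mathbf U+z$ is produced by a step function $y$ with $\|y\|_2\le\varepsilon\sqrt m$. It changes $\mathbf 1_{\{Z\ge0\}}$ only when $|Z|\le\|y\|_2$. Lemmas 2.1 and 5.2 therefore give
$$\bigl|\mathbb E_{A_n}[(\Phi(\mathbf U+z)-\Phi(\mathbf U))\mathbf 1_{\{Z\ge0\}}]\bigr|\le C\varepsilon\sqrt m\,(M^2+\log\nu).$$
The same bound holds without the indicator. Averaging in $z$, we may replace $\Phi$ by $\Phi_\varepsilon$ in the covariance at a cost $O(\varepsilon M^{14})$. By Lemma 2.1, replacing the indicator by $\chi(Z/\varepsilon)$ costs $O(\varepsilon M^2)$.

Finally, Theorem 2.3 and (5.2) give
$$|\operatorname{Cov}_{A_n}(\Phi_\varepsilon(\mathbf U),\chi(Z/\varepsilon))|\le Cm\varepsilon^{-2}(M/\nu)^{1/8}\le CM^{25}\nu^{-1/24}.$$
Since $\nu^{-1/24}\le M^{-41}$, all three terms are $O(M^{-16})$. ∎

### 5.3. The finite part

We compare two degrees of the same order, using the same parameters $M,N,m$ for both.

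**Proposition 5.4.** *Uniformly in $\varphi$, for all sufficiently large even $n$ and all even $n'\ge n$,*
$$|(n')^{3/4}P_{n'}-n^{3/4}P_n|\le Cn^{-1/1000}.$$

*Proof.* First let $n\le n'\le2n$. Take $\nu=n$ and $s=\log(n'/n)$. Define the two end factors
$$\alpha_n=\mathbb E_{A_n}\Phi(\mathbf U),\qquad\beta_n=\mathbb P_{A_n}\{Z_n\ge0\},$$
and define $\alpha_{n'},\beta_{n'}$ in the same way. Propositions 4.4 and 5.3, together with (4.5), give
$$n^{3/4}P_n=C_X^4M^{39/4}\alpha_n\beta_n+O(M^{-1}).\tag{5.4}$$
The same formula holds for $n'$.

Write $t_+=t_+(n)$, and put
$$D_-=\{Y_{[t_--s,t_-]}\ge0\},\qquad D_+=\{Y_{[t_+,t_++s]}\ge0\}.$$
By (2.2), both events have $\mathbb P_{A_n}$-probability bounded below. Since $A_{n'}=A_n\cap D_+$, Proposition 5.3 gives
$$\alpha_{n'}-\alpha_n=\frac{\operatorname{Cov}_{A_n}(\Phi(\mathbf U),\mathbf 1_{D_+})}{\mathbb P_{A_n}(D_+)}=O(M^{-16}).$$

For the other factor, use the Brownian motions $W_j'(v)=e^{-s/2}W_j(e^sv)$. Their sech processes are $X_j(t+s)$, and $Z_n(W')=Z_{n'}(W)$. The event $A_{n'}$ for $W$ is the event $A_n\cap D_-$ for $W'$. Hence
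$$\beta_{n'}-\beta_n=\frac{\operatorname{Cov}_{A_n}(\mathbf 1_{D_-},\mathbf 1_{\{Z_n\ge0\}})}{\mathbb P_{A_n}(D_-)}=O(M^{-16}).$$

Substitution in (5.4) proves the claim for $n'\le2n$. The general case follows by summing over the degrees $n,2n,4n,\ldots$. ∎

*Proof of Theorem 1.1.* Take $\varphi=\mathbf 1_{\{a_0>0\}}$, so that $P_n=\mathbb P\{f_n>0\text{ on }\mathbb R\}$. By Proposition 5.4, there is $C_+\in[0,\infty)$ such that
$$n^{3/4}P_n=C_++O(n^{-1/1000}).$$
If $C_+$ were zero, we would have $P_n=O(n^{-3/4-1/1000})$, which contradicts (1.3). Thus $C_+>0$.

The same argument for the coefficients $-a_k$ gives a constant $C_->0$ for the event $\{f_n<0\text{ on }\mathbb R\}$. A real polynomial has no real zero exactly when one of these two disjoint events occurs. The theorem follows with $C_*=C_++C_-$. ∎

*Proof of Corollary 1.2.* For a Borel set $S\subset\mathbb R^{k_0+1}$, apply Proposition 5.4 with $\varphi=\mathbf 1_S\mathbf 1_{\{a_0>0\}}$, and apply its counterpart for the coefficients $-a_k$. The estimates are uniform in $S$. The measures
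$$S\longmapsto n^{3/4}\,\mathbb P\{(a_0,\ldots,a_{k_0})\in S,\ f_n\text{ has no real zero}\}$$
therefore converge in total variation at rate $O(n^{-1/1000})$. Their masses tend to $C_*>0$, and normalization proves the assertion. ∎
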